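\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\s{{\mathbb S}}
\def\Ds{(-\Delta)^s}
\def\PP{{\mathcal P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[]{On the critical dimension for extremal solutions of the fractional Laplacian in the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B^n\subset\R^n$, $n\geq2$, be the unit ball and let $0<s<1$. As $\lambda$ grows, the minimal solutions of $\Ds u=\lambda f(u)$ in $B^n$, $u=0$ outside $B^n$, increase to the \textit{extremal solution} $u^*$. We prove that $u^*$ is bounded for every admissible nonlinearity $f$ if and only if
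\[
\frac{\Gamma(\frac n2)\,\Gamma(1+s)}{\Gamma(\frac{n-2s}{2})}>\frac{\Gamma(\frac{n+2s}{4})^2}{\Gamma(\frac{n-2s}{4})^2}\,.
\]
When this inequality fails, in particular when $n\geq10$, the extremal solution for $f(u)=e^u$ is unbounded, and we find its behaviour at the origin. We also determine the exponents $p$ for which the extremal solution for $f(u)=(1+u)^p$ is unbounded.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{intro}

Let $B^n$ be the open unit ball of $\R^n$, $n\geq2$, and let $0<s<1$. We write
\[
\Ds u(x)=c_{n,s}\,{\rm P.V.}\!\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy\,,\qquad
[u]^2=\int_{\R^n}\big|(-\Delta)^{s/2}u\big|^2\,dx\,,
\]
where $c_{n,s}>0$ is chosen so that the symbol of $\Ds$ is $|\xi|^{2s}$. The space $H^s_0(B^n)$ consists of the functions in $H^s(\R^n)$ which vanish outside $B^n$. Our subject is the Dirichlet problem
\begin{equation}\label{problem}
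\Ds u=\lambda f(u)\quad{\rm in}\ B^n\,,\qquad u=0\quad{\rm in}\ \R^n\setminus B^n\,,
\end{equation}
with $\lambda>0$. We call $f$ \textit{admissible} if $f\in C^2([0,\infty))$ is nondecreasing, $f(0)>0$ and $f(t)/t\to\infty$ as $t\to\infty$. A solution $u$ is \textit{stable} if
\begin{equation}\label{stable}
[\varphi]^2\geq\int_{B^n}\lambda f'(u)\,\varphi^2\,dx\qquad\text{for all }\varphi\in H^s_0(B^n)\,.
\end{equation}

By a result of Ros-Oton and Serra \cite[Proposition 1.2]{RS2}, each admissible $f$ has a parameter $\lambda^*\in(0,\infty)$ with the following properties. For $\lambda>\lambda^*$ problem \eqref{problem} has no bounded solution. For $\lambda<\lambda^*$ it has a smallest positive bounded solution $u_\lambda$, which is stable and increases with $\lambda$. The limit
\[
u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda\in L^1(B^n)
\]
is called the \textit{extremal solution}. All these functions are radial and nonincreasing in $|x|$ (see \cite{BLW,SP}). The basic question is whether $u^*$ is bounded.

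The answer is governed by a homogeneous singular solution. To describe it, set
\[
b=\frac{n-2s}{2}\,,\qquad \Phi(z)=\frac{\Gamma(z+s)}{\Gamma(z)}\,,
\]
and introduce the constants
\begin{equation}\label{constants}
A_s(n,\beta)=4^s\,\Phi\Big(1+\frac\beta2\Big)\,\Phi\Big(b-\frac\beta2\Big)\quad(0\leq\beta<b)\,,\qquad
\alpha_s(n)=4^s\,\Phi\Big(\frac b2\Big)^2\,.
\end{equation}
The two \textit{model nonlinearities}, with their exponents $\beta$ and singular solutions $U_\lambda$, are
\begin{equation}\label{models}
\begin{array}{lll}
f(u)=e^u\,,&\beta=0\,,&U_\lambda(x)=\log\dfrac{A_s(n,0)}{\lambda\,|x|^{2s}}\,;\\[4mm]
f(u)=(1+u)^p\,,\ \ p>\dfrac{n+2s}{n-2s}\,,\quad&\beta=\dfrac{2s}{p-1}\,,\quad&U_\lambda(x)=\Big(\dfrac{A_s(n,\beta)}{p\,\lambda\,|x|^{2s}}\Big)^{\frac1{p-1}}-1\,.
\end{array}
\end{equation}
Our starting point is a known computation (see \cite{DDW,RO}).

\begin{proposition}\label{prop-singular}
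In both cases of \eqref{models}, $U_\lambda$ belongs to $H^s_{\rm loc}(\R^n)$ and satisfies
\[
\Ds U_\lambda=\lambda f(U_\lambda)\,,\qquad \lambda f'(U_\lambda)=\frac{A_s(n,\beta)}{|x|^{2s}}\,,
\]
pointwise in $\R^n\setminus\{0\}$ and in the sense of distributions in $\R^n$.
\end{proposition}

The number $\alpha_s(n)$ is the best constant in the fractional Hardy inequality. The stability of $U_\lambda$ therefore depends on the sign of
\begin{equation}\label{def-P}
\PP_s(n,\beta)=\alpha_s(n)-A_s(n,\beta)\,,\qquad \PP_s(n)=\PP_s(n,0)\,.
\end{equation}
Our goal is to show that the same sign decides whether $u^*$ is bounded.

Let us first review what is known. For the Laplacian, Joseph and Lundgren \cite{JL} and Cabr\'e and Capella \cite{CC} proved, respectively, the two parts of the following statement.

\begin{theorem}\label{Th-classical}
Let $s=1$. The extremal solution in $B^n$ is
\begin{itemize}
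\item[{\rm (i)}] unbounded for $f(u)=e^u$ if $n\geq10$;
\item[{\rm (ii)}] bounded for every admissible $f$ if $n\leq9$.
\end{itemize}
\end{theorem}

Part (ii) was later extended to general smooth domains in \cite{CFRS}. Brezis and V\'azquez \cite{BV} explained part (i) through the Hardy inequality. For a suitable $\lambda$, the function $U_\lambda$ vanishes on $\partial B^n$ and so solves the Dirichlet problem. If it is also stable, it must be the extremal solution.

This argument is not available when $s<1$, because $U_\lambda$ never vanishes on the whole complement of the ball. The results for $s<1$ have concerned boundedness. In general domains, $u^*$ is bounded for convex $f$ if $n<4s$, and for $f(u)=e^u$ if $n<10s$ (see \cite{RS2}). Interior estimates for $s=1/2$, $n\leq4$ are given in \cite{CS}, and a Liouville theorem for $e^u$ in \cite{HY}. In the ball, the best results known to us are due to Ros-Oton \cite{RO} and Sanz-Perela \cite{SP}, respectively.

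\begin{theorem}\label{Th-known}
Let $0<s<1$ and $n\geq2$. The extremal solution in $B^n$ is
\begin{itemize}
\item[{\rm (i)}] bounded for $f(u)=e^u$ if $\PP_s(n)<0$;
\item[{\rm (ii)}] bounded for every admissible $f$ if $n<2\big(s+2+\sqrt{2s+2}\,\big)$.
\end{itemize}
\end{theorem}

These works leave two questions open. The first is whether the condition in (i) is optimal. In fact, to our knowledge, no unbounded extremal solution of \eqref{problem} has been found for any $n$, $s$ and $f$. The second is whether the condition in (i) suffices for every $f$. We answer both.

\begin{theorem}\label{Th-main}
Let $0<s<1$ and $n\geq2$. The extremal solution in $B^n$ is
\begin{itemize}
\item[{\rm (i)}] unbounded for $f(u)=e^u$ if $\PP_s(n)\geq0$, and in this case
\begin{equation}\label{asymptotics}
u^*\leq U_{\lambda^*}\ \text{ in }B^n\,,\qquad \lim_{x\to0}\big(U_{\lambda^*}(x)-u^*(x)\big)=0\,;
\end{equation}
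\item[{\rm (ii)}] bounded for every admissible $f$ if $\PP_s(n)<0$.
\end{itemize}
\end{theorem}

At $s=1$ the formulas \eqref{constants} give $\PP_1(n)=(n-2)(n-10)/4$, in agreement with Theorem~\ref{Th-classical}. For powers we obtain the fractional version of the Joseph--Lundgren alternative.

\begin{theorem}\label{Th-power}
Let $0<s<1$, $n\geq2$, $p>1$ and $\beta=2s/(p-1)$. The extremal solution in $B^n$ for $f(u)=(1+u)^p$ is
\begin{itemize}
\item[{\rm (i)}] unbounded if $p>(n+2s)/(n-2s)$ and $\PP_s(n,\beta)\geq0$;
\item[{\rm (ii)}] bounded in all other cases.
\end{itemize}
\end{theorem}

Here the new statement is (i), while (ii) is a standard consequence of the Liouville theorem in \cite{DDW}. The next lemma translates the sign of $\PP_s(n)$ into a condition on the dimension.

\begin{lemma}\label{lemma-sign}
For each $s\in(0,1)$ there is $n_s^*\in\{8,9,10\}$ such that $\PP_s(n)\geq0$ if and only if $n\geq n_s^*$. Moreover, $\PP_s(n)<0$ implies $b<4$.
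\end{lemma}

\begin{corollary}\label{Cor}
Let $0<s<1$. The extremal solution in $B^n$ is
\begin{itemize}
\item[{\rm (i)}] unbounded for $f(u)=e^u$ if $n\geq n_s^*$, and so whenever $n\geq10$;
\item[{\rm (ii)}] bounded for every admissible $f$ if $2\leq n<n_s^*$, and so whenever $2\leq n\leq7$.
\end{itemize}
\end{corollary}

\begin{remark}
The numerical values in \cite{RO}, which we do not use in the proofs, give
\[
\begin{array}{c|ccc}
s&(0,\ 0.28206\ldots]&(0.28206\ldots,\ 0.63237\ldots]&(0.63237\ldots,\ 1)\\ \hline
n_s^*&8&9&10
\end{array}
\]
Thus Theorem~\ref{Th-main}\,(ii) goes beyond Theorem~\ref{Th-known}\,(ii), which we use where it applies, in the following cases: $n=7$ and $s\leq0.050\ldots$; $n=8$ and $0.282\ldots<s\leq0.354\ldots$; $n=9$ and $0.632\ldots<s\leq0.671\ldots$. We do not treat domains other than the ball.
\end{remark}

All proofs are in Section~\ref{proofs}, apart from some algebra left to the Appendix. We follow the scheme which Fardoun, Montaldo and Ratto \cite{FMR} applied to the equator map, and whose scalar prototype is in \cite{BV}. One subtracts a competitor from the homogeneous singular solution, tests the equation with the difference, and compares the resulting explicit potential with a sharp Hardy constant. In \cite{FMR} and \cite{BV} the difference has zero Dirichlet data, whereas here it changes sign outside the ball. The new step is to cut the difference off at a contact sphere and to show that the discarded part acts with a favourable sign. This rests on the total positivity, in the sense of \cite{K}, of the radial kernel of $\Ds$.

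We also draw on three earlier ideas. Counting sign changes in radial nonlocal problems is central in \cite{FLS}. Bounding the minimal branch by a singular solution which does not fit the boundary conditions was used for the bilaplacian in \cite{DDGM}. Finally, the test function in part (ii) is of the type used in \cite{CC,SP}. We reach the optimal range by computing its contribution exactly with the Mellin transform.

\section{Proofs of the results}\label{proofs}

We begin with the inequality for the Gamma function on which Theorem~\ref{Th-main}\,(ii) depends. Its proof is independent of the rest and is given at the end of the section.

\begin{proposition}\label{prop-gamma}
Assume that $2+\sqrt{2+2s}\leq b<4$ and $\Phi(1)\Phi(b)>\Phi(b/2)^2$. For $y\in\R$ put
\[
D_\eps(y)=\re\big[\Phi(1-\eps-iy)\,\Phi(b+\eps+iy)\big]-\big|\Phi(b/2+iy)\big|^2\,.
\]
Then there is $c>0$ such that $D_\eps(y)\geq c\,(1+|y|)^{2s-2}$ for all $y\in\R$ and all sufficiently small $\eps\geq0$.
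\end{proposition}

We write $B_r$ for the ball of radius $r$ centred at $0$, and identify a radial function with its profile. We shall use the following standard facts (see \cite{Bu,RS1}). The Green operator $G$ of $\Ds$ in $B^n$ maps $L^\infty(B^n)$ continuously into $C^s(\R^n)\cap H^s_0(B^n)$, and $G1$ is a positive multiple of $(1-|x|^2)_+^s$. Its kernel is positive and bounded above by $C|x-y|^{2s-n}$. On $B_{1/2}\times B_{1/2}$ it is bounded below by $c|x-y|^{2s-n}$. The bounded solutions of \eqref{problem} are the bounded solutions of $u=\lambda Gf(u)$. They satisfy the usual interior Schauder estimates, in which the values of $u$ far away enter only through $\|u\|_{L^1}$.

\begin{proof}[Proof of Proposition~\ref{prop-singular}]
The formula for the Fourier transform of a power gives, for $-b<\re z<s$,
\begin{equation}\label{power}
\Ds|x|^{2z}=4^s\,\Phi(-z)\,\Phi(b+z)\,|x|^{2z-2s}\,,
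\end{equation}
both away from the origin and in the sense of distributions. Note that
\begin{equation}\label{recurrence}
z\,\Phi(z+1)=(z+s)\,\Phi(z)\,.
\end{equation}
If $\beta=2s/(p-1)$, then \eqref{recurrence} yields $p\,\Phi(\beta/2)=\Phi(1+\beta/2)$. So the equation for $(1+u)^p$ is \eqref{power} with $z=-\beta/2$. Differentiating \eqref{power} at $z=0$ we get $\Ds(-2s\log|x|)=A_s(n,0)|x|^{-2s}$, which is the equation for $e^u$. The formula for $\lambda f'(U_\lambda)$ is immediate, and $U_\lambda\in H^s_{\rm loc}$ because $\beta<b$.
\end{proof}

Taking the gradient of \eqref{power} and using \eqref{recurrence}, we also obtain
\begin{equation}\label{power-vector}
\Ds\big(|x|^{2z-2}x\big)=4^s\,\Phi(1-z)\,\Phi(b+z)\,|x|^{2z-2-2s}x\qquad(0<\re z<s,\ x\neq0)\,.
\end{equation}

\begin{theorem}[\textbf{Hardy inequality} \cite{H,Y}]\label{Th-Hardy}
Every nonzero $\varphi\in H^s(\R^n)$ satisfies
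\[
[\varphi]^2>\alpha_s(n)\int_{\R^n}\frac{\varphi^2}{|x|^{2s}}\,dx\,.
\]
\end{theorem}

The following strong comparison principle is the heart of the paper. It is not a case of the usual maximum principle, since $U_\lambda<u$ near infinity.

\begin{lemma}\label{lemma-comparison}
Let $f$ be a model nonlinearity with $\PP_s(n,\beta)\geq0$. Let $u$ be a positive bounded radial solution of \eqref{problem} such that $u\leq U_\lambda$ in $B^n$. Then $u<U_\lambda$ in $\overline{B^n}\setminus\{0\}$.
\end{lemma}

\begin{proof}
Put $w=U_\lambda-u$ and $A=A_s(n,\beta)$. The function $w$ is smooth in $B^n\setminus\{0\}$. Since $f$ is convex, Proposition~\ref{prop-singular} gives
\begin{equation}\label{eq-w}
\Ds w=\lambda\big(f(U_\lambda)-f(u)\big)\leq\frac{A}{|x|^{2s}}\,w\qquad{\rm in}\ B^n\setminus\{0\}\,.
\end{equation}

\textbf{Step 1: the sign of $w$ outside the ball.}
We have $U_\lambda(1)\geq0$. If $U_\lambda(1)=0$, then $U_\lambda\leq C(1-|x|)$ just inside $\partial B^n$. This is incompatible with $U_\lambda\geq u\geq\lambda f(0)\,G1$, because $s<1$. Hence $w(1)=U_\lambda(1)>0$. Outside $B^n$ the function $w=U_\lambda$ is decreasing and eventually negative. So there is $R>1$ such that
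\begin{equation}\label{one-change}
w\geq0\ \text{ on }(0,R]\,,\qquad w<0\ \text{ on }(R,\infty)\,.
\end{equation}

\textbf{Step 2: the exterior of a contact sphere.}
Suppose, for a contradiction, that $w(r_0)=0$ for some $r_0\in(0,1)$. Fix a unit vector $e$ and define
\[
h(r)=\int_{|y|>r_0}\frac{w(y)}{|re-y|^{n+2s}}\,dy\qquad(0\leq r\leq r_0)\,.
\]
As $w$ has a local minimum at $r_0$, it vanishes there to second order, and the integral converges absolutely also for $r=r_0$. The equality in \eqref{eq-w} gives $\Ds w(r_0e)=0$, that is,
\begin{equation}\label{h-r0}
h(r_0)=-\int_{|y|<r_0}\frac{w(y)}{|r_0e-y|^{n+2s}}\,dy\leq0\,.
\end{equation}
We claim that $h\leq0$ on $[0,r_0]$. For $r<\rho$, the mean value of $|re-y|^{-n-2s}$ over the sphere $|y|=\rho$ is $\rho^{-n-2s}F(r^2/\rho^2)$, where
\[
F(\tau)=\sum_{j=0}^\infty\frac{(\frac n2+s)_j\,(1+s)_j}{(\frac n2)_j\ j!}\,\tau^j
\]
and $(a)_j=a(a+1)\cdots(a+j-1)$. Therefore
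\[
h(r)=|\s^{n-1}|\int_{r_0}^\infty w(\rho)\,F(r^2/\rho^2)\,\rho^{-1-2s}\,d\rho\,.
\]
The coefficients of $F$ are positive, so $t\mapsto\log F(e^t)$ is convex. It follows that, for fixed $r<r_0$, the positive function
\[
q(\rho)=\frac{F(r^2/\rho^2)}{F(r_0^2/\rho^2)}
\]
is nondecreasing on $(r_0,\infty)$. By \eqref{one-change} we then have $w(\rho)q(\rho)\leq w(\rho)q(R)$ for every $\rho>r_0$. We multiply this by $F(r_0^2/\rho^2)\rho^{-1-2s}$ and integrate. Using \eqref{h-r0}, we get $h(r)\leq q(R)\,h(r_0)\leq0$, as claimed.

\textbf{Step 3: testing with the truncated difference.}
Let $v=w$ in $B_{r_0}$ and $v=0$ elsewhere. Then $v\geq0$ and $v\not\equiv0$. Also, $v\in H^s_0(B_{r_0})$ by Proposition~\ref{prop-singular} and because $w(r_0)=0$. For $0<|x|<r_0$, Step 2 and \eqref{eq-w} give
\[
\Ds v(x)=\Ds w(x)+c_{n,s}\,h(|x|)\leq\frac{A}{|x|^{2s}}\,v(x)\,.
\]
Since $n>2s$, a point has zero capacity, and $v$ is a limit in $H^s$ of nonnegative functions in $C_0^\infty(B_{r_0}\setminus\{0\})$. We may thus test the last inequality with $v$, and we find
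\[
[v]^2-\alpha_s(n)\int_{\R^n}\frac{v^2}{|x|^{2s}}\,dx\leq-\PP_s(n,\beta)\int_{\R^n}\frac{v^2}{|x|^{2s}}\,dx\leq0\,.
\]
This contradicts Theorem~\ref{Th-Hardy}.
\end{proof}

We now carry this comparison along the branch of minimal solutions.

\begin{proposition}\label{prop-unbounded}
Let $f$ be a model nonlinearity with $\PP_s(n,\beta)\geq0$. Then $u^*$ is unbounded and $u^*\leq U_{\lambda^*}$ in $B^n$.
\end{proposition}

\begin{proof}
Let $A=A_s(n,\beta)$. For $v\in C(\overline{B^n})$ with $v>-1$, put
\[
\mathcal M(\lambda,v)=\max_{|x|\leq1}\ \lambda\,|x|^{2s}f'(v(x))\,.
\]
This is a continuous function of $(\lambda,v)$. As $f'$ is strictly increasing, $\mathcal M(\lambda,v)<A$ holds if and only if $v<U_\lambda$ in $\overline{B^n}\setminus\{0\}$. The function $\lambda\mapsto\mathcal M(\lambda,u_\lambda)$ is increasing and tends to $0$ as $\lambda\to0$. Define
\[
\Lambda=\sup\big\{\lambda\in(0,\lambda^*):\mathcal M(\lambda,u_\lambda)<A\big\}\,,\qquad u=\lim_{\lambda\uparrow\Lambda}u_\lambda\,.
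\]
Then $u\leq U_\Lambda$ in $B^n$. It suffices to show that $u$ is unbounded, since this forces $\Lambda=\lambda^*$ and $u=u^*$.

Suppose that $u$ is bounded. Then it is a radial solution of \eqref{problem} with $\lambda=\Lambda$, and Lemma~\ref{lemma-comparison} gives $\mathcal M(\Lambda,u)<A$. Consider the map $(\mu,v)\mapsto v-\mu\,Gf(v)$ near $(\Lambda,u)$ in $\R\times C(\overline{B^n})$. Its derivative with respect to $v$ at $(\Lambda,u)$ is a compact perturbation of the identity. Any element $\varphi$ of the kernel lies in $H^s_0(B^n)$ and satisfies
\[
[\varphi]^2=\int_{B^n}\Lambda f'(u)\,\varphi^2\,dx\leq\alpha_s(n)\int_{B^n}\frac{\varphi^2}{|x|^{2s}}\,dx\,,
\]
so $\varphi=0$ by Theorem~\ref{Th-Hardy}. By the implicit function theorem, for all $\mu$ near $\Lambda$ there is a positive bounded solution $v_\mu$ with parameter $\mu$ and with $\mathcal M(\mu,v_\mu)<A$. In particular $\Lambda<\lambda^*$. For $\mu$ slightly larger than $\Lambda$, minimality gives $u_\mu\leq v_\mu$, and hence $\mathcal M(\mu,u_\mu)<A$. This contradicts the definition of $\Lambda$.
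\end{proof}

For the other half of the theorem we derive a stability inequality in which $f$ no longer appears.

\begin{proposition}\label{prop-stability}
Let $f$ be admissible and $0<\eps<\min\{s,1/4\}$. Fix a smooth radial function $\zeta$ which equals $1$ on $B_{1/2}$ and has support in $B_{3/4}$. For $\lambda<\lambda^*$ put $\tilde u=\zeta u_\lambda$ and
\[
g(t)=e^{(1-2\eps)t}\,\tilde u'(e^t)=\int_\R\hat g(y)\,e^{2iyt}\,dy\,.
\]
Then, with $C$ independent of $\lambda$,
\begin{equation}\label{stab-Mellin}
\int_\R D_\eps(y)\,|\hat g(y)|^2\,dy\leq C\big(1+u_\lambda(0)\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
We write $u=u_\lambda$. Since $u^*$ is integrable and nonincreasing, and $u\leq u^*$, the functions $u$ are uniformly bounded in $L^1(\R^n)$ and in $L^\infty(\R^n\setminus B_{1/16})$. By the interior estimates and $f\in C^2$, each $u$ is in $C^{2+s}_{\rm loc}(B^n)$, and the $C^{2+s}$ norm of $u$ on $\{1/8\leq|x|\leq7/8\}$ is bounded independently of $\lambda$. Set
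\[
X=\nabla\tilde u=|x|^{2\eps-2}\,x\,g(\log|x|)\,,\qquad E=\Ds X-\lambda f'(u)\,X\,.
\]
We claim that $|E|\leq C$ in $B_{3/4}$. In $B_{1/4}$, differentiation of \eqref{problem} gives $E=-\nabla\Ds\big((1-\zeta)u\big)$, which is bounded by $C\|u\|_{L^1}$. On $B_{3/4}\setminus B_{1/4}$, both terms of $E$ are controlled by the uniform bounds above, because $2+s>1+2s$.

The function $g$ is of class $C^{1+s}$, vanishes for $t\geq0$, and decays exponentially in this norm as $t\to-\infty$. We take as test function
\[
\varphi=|x|^{-b}g(\log|x|)\in H^s_0(B^n)\,,\qquad\text{so that}\qquad\varphi^2=|x|^{2-2b-4\eps}|X|^2\,.
\]
Then \eqref{stable} reads
\begin{equation}\label{stab-X}
\int|x|^{2-2b-4\eps}\,X\cdot\Ds X\,dx-[\varphi]^2\leq\int|x|^{2-2b-4\eps}\,X\cdot E\,dx\,.
\end{equation}
Since $u$ is nonincreasing, the right side is at most
\[
C\int_0^1r^{1+2s-4\eps}\,|\tilde u'(r)|\,dr\leq C\big(1+u(0)\big)\,.
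\]
To compute the left side, we expand $g$ in the exponentials $e^{2iyt}$. We apply \eqref{power} to $\varphi$ with $z=-b/2+iy$, and \eqref{power-vector} to $X$ with $z=\eps+iy$. As $n=2b+2s$, the measure in both integrals becomes $dt=dr/r$. With $\kappa=4^s\pi|\s^{n-1}|$, Plancherel's theorem gives
\begin{align*}
[\varphi]^2&=\kappa\int_\R|\Phi(b/2+iy)|^2\,|\hat g|^2\,dy\,,\\
\int|x|^{2-2b-4\eps}\,X\cdot\Ds X\,dx&=\kappa\int_\R\re\big[\Phi(1-\eps-iy)\,\Phi(b+\eps+iy)\big]\,|\hat g|^2\,dy\,.
\end{align*}
These identities hold first for $g\in C^\infty_0(\R)$, and then for our $g$ by approximation, since $1+s>2s$. Inserting them in \eqref{stab-X} we obtain \eqref{stab-Mellin}.
\end{proof}

We can now prove the two theorems.

\begin{proof}[\textbf{Proof of Theorem~\ref{Th-main}}]
(i) In view of Proposition~\ref{prop-unbounded}, only the limit in \eqref{asymptotics} remains to be proved. Let $A=A_s(n,0)$ and $w=U_{\lambda^*}-u^*$, so that $w\geq0$ in $B^n$. The function $H=U_{\lambda^*}-G(A|x|^{-2s})$ satisfies $\Ds H=0$ in $B^n$, so it is bounded in $B_{1/2}$. By monotone convergence $u^*=G(\lambda^*e^{u^*})$, and hence
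\[
w=H+G\big(A|x|^{-2s}(1-e^{-w})\big)\qquad{\rm in}\ B^n\,.
\]
We claim that
\begin{equation}\label{Dini}
\int_0^{1/2}\big(1-e^{-w(r)}\big)\,\frac{dr}{r}<\infty\,.
\end{equation}
If not, Fatou's lemma and the lower bound for the kernel of $G$ give $w(x)\to\infty$ as $x\to0$. Then $\lambda^*e^{u^*}\leq\frac12A|x|^{-2s}$ near $0$, and so
\[
u^*\leq\tfrac12\,G(A|x|^{-2s})+C\leq-s\log|x|+C\qquad\text{near }0\,.
\]
It follows that $e^{u^*}\leq C|x|^{-s}$ in $B^n$. But then $u^*=G(\lambda^*e^{u^*})$ is bounded, which is false. This proves \eqref{Dini}.

Since $u^*$ is nonincreasing, $w(\rho)\geq w(r)-2s\log(\rho/r)$ for $\rho\geq r$. Thus $w(r)\geq2\delta>0$ implies $w\geq\delta$ on $[r,e^{\delta/(2s)}r]$. By \eqref{Dini} this cannot happen for arbitrarily small $r$. Hence $w(r)\to0$ as $r\to0$.

(ii) By Theorem~\ref{Th-known}\,(ii), we may assume that $n\geq2(s+2+\sqrt{2s+2})$, that is, $b\geq2+\sqrt{2+2s}$. The hypothesis $\PP_s(n)<0$ says that $\Phi(1)\Phi(b)>\Phi(b/2)^2$, and it implies $b<4$ by Lemma~\ref{lemma-sign}. Propositions~\ref{prop-gamma} and \ref{prop-stability} therefore give, for a fixed small $\eps>0$,
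\[
\int_\R(1+|y|)^{2s-2}\,|\hat g(y)|^2\,dy\leq C\big(1+u_\lambda(0)\big)\,.
\]
Let $\vartheta$ be a Schwartz function on $\R$ which equals $e^{2\eps t}$ for $t\leq0$. Then
\[
u_\lambda(0)=-\int_0^1\tilde u'(r)\,dr=-\int_\R\vartheta(t)\,g(t)\,dt\,.
\]
By Plancherel's theorem and the Cauchy--Schwarz inequality, $u_\lambda(0)^2\leq C(1+u_\lambda(0))$. So $\|u_\lambda\|_{L^\infty}=u_\lambda(0)$ is bounded independently of $\lambda$, and $u^*$ is bounded.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{Th-power}}]
Part (i) is contained in Proposition~\ref{prop-unbounded}. For (ii) we use \cite[Theorem 1.1]{DDW}. Applied to bounded classical solutions, it states that a stable solution of $\Ds v=|v|^{p-1}v$ in $\R^n$ vanishes identically if $1<p\leq(n+2s)/(n-2s)$, or if $p>(n+2s)/(n-2s)$ and $A_s(n,\beta)>\alpha_s(n)$.

Suppose that $M_\lambda=1+u_\lambda(0)\to\infty$ as $\lambda\uparrow\lambda^*$, and define $\rho_\lambda\to0$ by $\lambda\rho_\lambda^{2s}M_\lambda^{p-1}=1$. The functions $v_\lambda(x)=(1+u_\lambda(\rho_\lambda x))/M_\lambda$ satisfy $0<v_\lambda\leq v_\lambda(0)=1$, and they are stable solutions of $\Ds v=v^p$ in $B_{1/\rho_\lambda}$. By the interior estimates, a subsequence converges locally uniformly to a bounded stable classical solution $v$ in $\R^n$ with $v(0)=1$. This is a contradiction.
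\end{proof}

For the two remaining proofs we need the logarithmic derivative of $\Phi$. If $\psi=\Gamma'/\Gamma$ and $\re z>0$, then
\begin{equation}\label{chi}
\chi(z):=\frac{\Phi'(z)}{\Phi(z)}=\int_0^s\psi'(z+\sigma)\,d\sigma=\int_0^\infty e^{-zt}k(t)\,dt\,,\qquad k(t)=\frac{1-e^{-st}}{1-e^{-t}}\,.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lemma-sign}]
The inequality $\PP_s(n)\geq0$ is equivalent to $L(b)\leq0$, where
\[
L(x)=\log\frac{\Phi(1)\,\Phi(x)}{\Phi(x/2)^2}\,.
\]
By \eqref{chi},
\[
-L'(x)=\chi(x/2)-\chi(x)=\int_0^\infty e^{-xt}\big(2k(2t)-k(t)\big)\,dt\,.
\]
Since $k(2t)/k(t)=(1+e^{-st})/(1+e^{-t})\geq1$, the function $-L'$ is positive and decreasing. From \eqref{recurrence} we obtain
\[
L(4)=\log(1-\tau)\,,\qquad \tau=\frac{s(1-s)}{6(1+s)}\leq\min\Big\{\frac s6,\frac1{24}\Big\}\,,
\]
so $-4s/23\leq L(4)<0$. Hence $\PP_s(n)>0$ whenever $b\geq4$, and in particular when $n\geq10$. If $n\leq7$, then $b\leq7/2-s$ and
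\[
L(b)-L(4)\geq\Big(\frac12+s\Big)\big(\chi(2)-\chi(4)\big)=\Big(\frac12+s\Big)\Big(\frac{s}{2(2+s)}+\frac{s}{3(3+s)}\Big)\geq\frac{13s}{72}>\frac{4s}{23}\,.
\]
Thus $L(b)>0$ in this case. The lemma follows because $L$ is decreasing.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-gamma}]
By symmetry we may assume $y\geq0$. Put $Y=y^2$, $m=1+s$ and $d=4-b$. The hypothesis on $b$ gives
\begin{equation}\label{d}
0<d\leq\frac{2(1-s)}{2+\sqrt{2+2s}}<0.59\,(1-s)\,.
\end{equation}

\textbf{Step 1: comparison with $b=4$.}
Define
\[
Z_b(y)=\frac{\Phi(1-iy)\,\Phi(b+iy)}{|\Phi(b/2+iy)|^2}\,,\qquad\text{so that}\qquad D_0(y)=|\Phi(b/2+iy)|^2\big(\re Z_b(y)-1\big)\,.
\]
By \eqref{recurrence},
\begin{equation}\label{Z4}
Z_4(y)=\frac{(1-iy)(2+s+iy)(3+s+iy)}{(1+s-iy)(2+iy)(3+iy)}\,.
\end{equation}
We write $\re Z_4(y)=1+N(Y)$.

A continuous argument of $Z_b(y)$ is $-\theta_b$, where $\theta_b=-\int_1^b\im\chi(x+iy)\,dx$. The series $\psi'(z)=\sum_{j\geq0}(z+j)^{-2}$ shows that $\im\chi(x+iy)\leq0$. Hence
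\[
0\leq\theta_b\leq\theta_4=\sum_{j=1}^3\Big(\arctan\frac yj-\arctan\frac y{j+s}\Big)\leq\arctan y<\frac\pi2\,.
\]
Moreover $|Z_b|=|Z_4|\,e^{I}$, where
\[
I(y)=\int_0^d\re\big[\chi(2-\tau/2+iy)-\chi(4-\tau+iy)\big]\,d\tau\,.
\]
It follows that $\re Z_b>0$ and
\begin{equation}\label{J}
\log\re Z_b(y)\geq J(y):=\log\big(1+N(Y)\big)+I(y)\,.
\end{equation}
Equality holds at $y=0$, so $J(0)>0$ by hypothesis. In the Appendix we check that
\begin{align}
N(Y)&\leq\frac19&&\text{for }Y\geq0\,,\label{N1}\\
N(Y)-N(0)&\geq\frac{29}{44}\,\frac{s(1-s)\,Y}{m(m^2+Y)}&&\text{for }0\leq Y\leq2\,,\label{N2}\\
N(Y)&\geq\frac{56}{33}\,\frac{s(1-s)}{12+Y}&&\text{for }Y\geq2\,.\label{N3}
\end{align}

\textbf{Step 2: the range $Y\leq2$.}
We have
\[
k(t)=e^{(1-s)t/2}\,\frac{\sinh(st/2)}{\sinh(t/2)}\leq s\,e^{(1-s)t/2}\,,
\]
and $2-d/2-(1-s)/2\geq m$ by \eqref{d}. So \eqref{chi} and \eqref{d} give
\[
I(0)-I(y)\leq s\,d\int_0^\infty e^{-mt}(1-\cos yt)\,dt\leq0.59\,\frac{s(1-s)\,Y}{m(m^2+Y)}\,.
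\]
On the other hand, by \eqref{N1} and \eqref{N2},
\[
\log\frac{1+N(Y)}{1+N(0)}\geq\frac{N(Y)-N(0)}{1+N(Y)}\geq\frac9{10}\cdot\frac{29}{44}\,\frac{s(1-s)\,Y}{m(m^2+Y)}\,.
\]
Since $261/440>0.59$, we conclude that $J(y)\geq J(0)>0$.

\textbf{Step 3: the range $Y\geq2$.}
The function $\psi'$ is bounded on $\{\re z\geq1/2\}$, and the reflection formula gives $\re\psi'(\frac12+i\eta)=\pi^2/(2\cosh^2\pi\eta)$. By the Poisson formula, for $a>0$,
\[
\re\psi'\Big(\frac12+a+iy\Big)=\int_\R\frac{a}{a^2+(y-\eta)^2}\,d\nu(\eta)\,,\qquad d\nu=\frac{\pi\,d\eta}{2\cosh^2\pi\eta}\,.
\]
Here $\nu$ is a probability measure with $\int\eta^2\,d\nu=1/12$. In view of \eqref{chi}, we apply this formula with
\[
a_1=\frac32-\frac\tau2+\sigma\,,\qquad a_2=\frac72-\tau+\sigma\qquad(0\leq\tau\leq d,\ 0\leq\sigma\leq s)\,.
\]
Let $S=a_1+a_2$ and $Q=a_1a_2$. Then $0<a_2-a_1\leq2$, $S\geq4$ and $S^2-Q\geq\frac34S^2\geq12$. For every $T\geq0$,
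\[
\frac{a_1}{a_1^2+T}-\frac{a_2}{a_2^2+T}=-\frac{(a_2-a_1)(T-Q)}{(T-Q)^2+S^2\,T}\geq-\frac{2}{12+T}\,.
\]
Indeed, this is clear if $T\leq Q$, while for $T>Q$ the denominator is at least $(T-Q)(T-Q+S^2)$. Next, the triangle inequality gives
\[
\frac{12+y^2}{12+(y-\eta)^2}\leq\Big(1+\frac{|\eta|}{\sqrt{12}}\Big)^2\,,
\]
and the $\nu$-integral of the right side is at most $(13/12)^2$. Taking $T=(y-\eta)^2$, integrating in $\eta$, $\sigma$, $\tau$ and using \eqref{d}, we find
\[
I(y)\geq-\Big(\frac{13}{12}\Big)^2\frac{2\,s\,d}{12+Y}\geq-1.4\,\frac{s(1-s)}{12+Y}\,.
\]
By \eqref{N1} and \eqref{N3},
\[
\log\big(1+N(Y)\big)\geq\frac9{10}N(Y)\geq1.5\,\frac{s(1-s)}{12+Y}\,.
\]
Therefore $J(y)\geq0.1\,s(1-s)/(12+Y)$.

\textbf{Step 4: conclusion.}
Steps 2 and 3, together with \eqref{J}, give $\re Z_b(y)-1\geq c\,(1+y)^{-2}$. By Stirling's formula, as $|z|\to\infty$ in the right half-plane,
\[
\Phi(z)=z^s\big(1+O(|z|^{-1})\big)\,,\qquad\chi(z)=\frac sz+O(|z|^{-2})\,.
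\]
Hence $D_0(y)\geq c\,(1+y)^{2s-2}$. Finally,
\[
\partial_\eps D_\eps(y)=\re\Big[\Phi(1-\eps-iy)\,\Phi(b+\eps+iy)\,\big(\chi(b+\eps+iy)-\chi(1-\eps-iy)\big)\Big]\,.
\]
As $y\to\infty$, uniformly for $0\leq\eps\leq1/4$, the expression in square brackets equals
\[
y^{2s}\big(1+O(y^{-1})\big)\big(-2is\,y^{-1}+O(y^{-2})\big)\,.
\]
Its leading term is imaginary, so its real part is $O(y^{2s-2})$. Thus $|D_\eps(y)-D_0(y)|\leq C\eps\,(1+y)^{2s-2}$ for all $y\geq0$, and the proposition follows.
\end{proof}

\section{Appendix}\label{Appendix}

We verify \eqref{N1}--\eqref{N3}. Recall that $m=1+s\in(1,2)$ and $Y=y^2$. The partial fraction decomposition of \eqref{Z4} is
\[
Z_4(y)=1-\frac{s(3+2s)(4+2s)}{(3+s)(4+s)}\,\frac1{m-iy}+\frac{3s(1+s)}{3+s}\,\frac1{2+iy}+\frac{4s(1-s)}{4+s}\,\frac1{3+iy}\,.
\]
Taking real parts we obtain
\begin{equation}\label{N}
N(Y)=s(1-s)\,\frac{4Y^2+(16+6m)Y-6m}{(m^2+Y)(4+Y)(9+Y)}\,.
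\end{equation}
The numerator of this fraction is at most $4Y(Y+9)$, and $s(1-s)\leq1/4$. Hence
\[
N(Y)\leq\frac{Y}{(1+Y)(4+Y)}\leq\frac19\,,
\]
which is \eqref{N1}. Next, $N(0)=-s(1-s)/(6m)$, and so
\[
N(Y)-N(0)=\frac{s(1-s)\,Y}{m(m^2+Y)}\cdot\frac{Y^2+(m^2+24m+13)Y+49m^2+96m+36}{6(4+Y)(9+Y)}\,.
\]
The last factor is increasing in $m$. At $m=1$ it equals
\[
\frac16\Big(1+\frac9{4+Y}+\frac{16}{9+Y}\Big)\,,
\]
which is at least $29/44$ for $Y\leq2$. This gives \eqref{N2}. Finally, let $Y\geq2$. The numerator in \eqref{N} is then at least $4Y(Y+4)$, and $m^2+Y\leq4+Y$. Therefore
\[
N(Y)\geq\frac{4s(1-s)\,Y}{(4+Y)(9+Y)}\,.
\]
Inequality \eqref{N3} now follows from
\[
33\,Y(12+Y)-14\,(4+Y)(9+Y)=(Y-2)(19Y+252)\geq0\,.
\]

\end{document}
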